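# Kinetic limit for a weakly anharmonic crystal out of equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a pinned harmonic crystal on a periodic lattice of side $L$ in dimension $d\ge3$, perturbed by a cubic pair potential of strength $\lambda$. The initial state is Gaussian, with an arbitrary Hölder continuous spectrum. We prove that, as $L\to\infty$ and $\lambda\to0$, the spectrum follows the nonlinear three-phonon Boltzmann equation of Peierls up to time $\delta\lambda^{-2}$, where $\delta$ depends on neither $L$ nor $\lambda$. The dynamics is Hamiltonian, without noise or damping. The proof uses a low/high-frequency decomposition to bound the first two Duhamel operators as random matrices. Gaussian concentration then transfers these bounds to the Picard iterates of high order.

**Contents.** 1. Introduction. 2. Resonant sets. 3. Operator norm estimates. 4. Lipschitz estimates. 5. Diagrammatic. 6. Convergence of the series. 7. Exact solution and final comparison. A. Proof of Proposition 1.1.

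## 1. Introduction

### 1.1 Background and motivations

Our subject is the kinetic description of a classical crystal far from equilibrium. We first recall what is known, and then describe the idea from which we start.

#### 1.1.1 The phonon Boltzmann equation

In 1929, Peierls [Pei29] described the vibrations of a weakly anharmonic crystal as a gas of phonons which merge and split. His equation underlies the theory of heat conduction in insulators, and it was the first wave kinetic equation. Spohn [Spo06] formulated its derivation as a scaling limit and supported it by formal arguments. The problem is to prove the analogue of Lanford's theorem: validity of the nonlinear equation on a fixed fraction of the kinetic time. See [GLM26] for a recent review.

For the cubic Schrödinger equation, Deng and Hani reached the kinetic time [DH23a], and then the whole lifespan of the kinetic solution [DH23b]. Their proofs use the quadratic dispersion relation. On a lattice, Lukkarinen and Spohn [LS11] reached the kinetic time for time correlations in equilibrium. The results on the $\beta$-FPUT chain [VW26] concern shorter times.

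For three-wave interactions, Ampatzoglou, Collot and Germain [ACG25] and Ma [Ma22] approach the kinetic time up to an arbitrarily small power. Staffilani and Tran [ST21] reach it for a lattice equation with noise. See also [Bru26] on a quadratic Schrödinger equation. To our knowledge, the nonlinear Peierls equation had not been derived on the kinetic time scale from any deterministic lattice dynamics.

#### 1.1.2 Low and high interactions

The basic obstacle is that the number of Feynman diagrams grows factorially with their order. De Suzzoni, Stingo and Touati [dSST25] overcame it for a Klein–Gordon system by cutting sums of frequencies at a small power of the coupling. A *high* interaction gains a power by oscillation. A *low* interaction gains a power by volume, unless the Wick pairing itself forces it to be low. These *self-coupled* interactions are too rigid to produce factorial growth. No arithmetic information on the dispersion relation is needed.

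The limit in [dSST25], as in the subsequent work [Zah26], is governed by exact resonances and is not kinetic. We use the same principle in a collisional regime.

#### 1.1.3 Presentation of the result

Theorem 1.1 derives the spatially homogeneous Peierls equation up to a fixed multiple of the kinetic time, in every dimension $d\ge3$. The initial spectrum need not be small or close to equilibrium.

We apply the low/high decomposition to operators with one or two vertices. It shows that an interacting mode has a bounded number of possible partners among any polylogarithmic number of modes. This gives operator norm bounds without logarithmic loss, which can be iterated. As a result, we never need to show that a diagram gains more than one small power of $\lambda$.

### 1.2 The anharmonic crystal

**The system.** Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $N=L^d$ and $\Lambda^*=\frac{2\pi}L\Lambda$. We view $\Lambda^*$ inside $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, which carries its probability measure $dk$. Set $\operatorname{Av}_k=N^{-1}\sum_{k\in\Lambda^*}$ and $\hat\phi(k)=N^{-1/2}\sum_xe^{-ik\cdot x}\phi_x$. The real displacements $\phi_x$ evolve under the Hamiltonian
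$$H=\frac12\sum_{x\in\Lambda}\dot\phi_x^2+\frac12\sum_{k\in\Lambda^*}\omega(k)^2|\hat\phi(k)|^2+\frac\lambda3\sum_{x\in\Lambda}\sum_{e\in\mathbb Z^d}\gamma_e(\phi_{x+e}-\phi_x)^3. \tag{1.1}$$
Here $\gamma$ is real and finitely supported, and $\omega$ is smooth, even and positive. We write
$$T=\lambda^{-2},\qquad \ell=\log T,\qquad \langle a\rangle=(1+|a|^2)^{1/2}.$$

**The dispersion relation.** A *phase at $p$* is one of the functions
$$\Omega(k)=\pm\omega(p)\pm\omega(k)\pm\omega(p-k).$$
We denote by $\Theta_y(k)$ either of the functions $\omega(k)\pm\omega(k+y)$.

We assume that there are a finite subgroup $\mathcal Z\subset\mathbb T^d$ and constants $0<c_0<\min\omega$ and $0<\kappa<1$ with the following properties. Write $|y|_{\mathcal Z}=\operatorname{dist}(y,\mathcal Z)$. For a phase $\Omega$ at $p$, $|\tau|\le4c_0$ and $0<\eta\le c_0$, put $S=\{|\Omega-\tau|\le\eta\}$. Uniformly in these parameters and in $y\in\mathbb T^d$, $\tau'\in\mathbb R$, $0<r\le1$:

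* **(H1)** If $|p|_{\mathcal Z}\le c_0$, then $|\Omega|\ge4c_0$ everywhere.
* **(H2)** $|S|\lesssim\eta$. The part of $S$ where $\min(|\nabla\Omega|,|\det\nabla^2\omega|,|k-y|)\le r$ has measure $\lesssim\eta r^\kappa$.
* **(H3)** $|\{|\omega-\tau'|\le r\}|\lesssim r^\kappa$, and
$$|\{|\Theta_y-\tau'|\le r\}|\lesssim\frac{r^\kappa}{|y|_{\mathcal Z}},\qquad |S\cap\{|\Theta_y-\tau'|\le r\}|\lesssim\frac{\eta r^\kappa}{\min(|y|_{\mathcal Z},|y+p|_{\mathcal Z})}.$$

The last bound plays the role of the crossing estimates of [EY00, LS11]. The following example is checked in Appendix A.

**Proposition 1.1.** *If $d\ge3$ and $\omega_0>1$, then $\omega(k)=\omega_0+\sum_{j=1}^d(1-\cos k_j)$ satisfies (H1)–(H3).*

This crystal has forces of finite range. It has three-phonon collisions when $\omega_0<d/2$, so the example is nontrivial already for $d=3$.

**The initial data.** Let $a(t,k)=(2\omega(k))^{-1/2}(\omega(k)\hat\phi+i\partial_t\hat\phi)$. We take $a(0,k)=\sqrt{f_{\rm in}(k)}\,g_k$, where $f_{\rm in}\ge0$ and the $g_k$ are independent standard complex Gaussians.

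**First order formulation.** For $\xi=(k,\sigma)\in\Xi=\Lambda^*\times\{\pm1\}$, put $-\xi=(-k,-\sigma)$ and $\omega(\xi)=\sigma\omega(k)$. A spectrum is extended by $f(\xi)=f(\sigma k)$. Define
$$u(t,k,+)=e^{iTt\omega(k)}a(Tt,k),\qquad u(t,-\xi)=\overline{u(t,\xi)}.$$
Thus $u$ lies in the real subspace $\mathcal H=\{u(-\xi)=\overline{u(\xi)}\}$ of the Euclidean space $\mathbb C^\Xi$. Hamilton's equations become $\dot u=B_t(u,u)$, where
$$B_t(X,Y)(\xi)=-i\sigma\sqrt{\frac TN}\sum_{\substack{\xi_1,\xi_2\\k_1+k_2=k}}b(-k,k_1,k_2)\,e^{iTt\Omega}X(\xi_1)Y(\xi_2), \tag{1.2}$$
$$\Omega=\omega(\xi)-\omega(\xi_1)-\omega(\xi_2),\qquad b(k_1,k_2,k_3)=\sum_e\gamma_e\prod_{j=1}^3\frac{e^{ik_j\cdot e}-1}{\sqrt{2\omega(k_j)}}.$$
We only use that $b$ is smooth and symmetric, that $b(-\,\cdot)=\bar b$, and that $b$ vanishes when one of its arguments does.

### 1.3 Statement of the main theorem

With $k_2=k-k_1$, the Peierls equation is $\partial_tf=\mathcal C(f)$, $f(0)=f_{\rm in}$, where
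$$\mathcal C(f)(\xi)=4\pi\sum_{\sigma_1,\sigma_2}\int|b(-k,k_1,k_2)|^2\,\delta_{\rm D}(\Omega)\big[f(\xi_1)f(\xi_2)-\sigma\sigma_1f(\xi)f(\xi_2)-\sigma\sigma_2f(\xi)f(\xi_1)\big]dk_1. \tag{1.3}$$
The Dirac mass $\delta_{\rm D}(\Omega)$ is given a meaning in Lemma 2.2.

**Theorem 1.1.** *Let $d\ge3$, assume (H1)–(H3), and let $f_{\rm in}\ge0$ be Hölder continuous. There exist $\beta,\delta>0$, depending only on $\omega,\gamma,f_{\rm in}$, such that the following holds for every $A\ge2$, all sufficiently small $\lambda$, and $T^{1+1/A}\le L\le T^A$.*

*(i) The Peierls equation has a unique solution $f\in C([0,\delta],C^\beta(\mathbb T^d))$.*

*(ii) On an event $\mathcal E$ of probability at least $1-\exp(-\ell^{4/3})$, the flow of (1.1) exists up to time $\delta T$.*

*(iii) We have*
$$\sup_{t\le\delta}\ \sup_{k\in\Lambda^*}\Big|\mathbb E\big(\mathbf 1_{\mathcal E}|a(Tt,k)|^2\big)-f(t,k)\Big|\le\exp(-\ell^{9/10}).$$

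*(iv) For $t\le\delta$ and every function $\chi$ on $\Lambda^*$ with $|\chi|\le1$,*
$$\Big\|\mathbf 1_{\mathcal E}\operatorname{Av}_k\chi(k)\big(|a(Tt,k)|^2-f(t,k)\big)\Big\|_{L^2(\mathbb P)}\le\exp(-\ell^{9/10}).$$

**The regime.** The lower bound on $L$ makes the crystal larger than a mean free path. The event $\mathcal E$ is needed because a cubic potential is not bounded below.

**The scope.** Like Lanford's theorem, the result is local in kinetic time. It does not cover inhomogeneous data or unpinned crystals. Nor does it cover the on-site cubic potential that [Spo06] uses in place of a pair potential, since $b$ would then not vanish on the zero mode.

### 1.4 Sketch of proof

Let $u_0=u(0)$, and define the Picard iterates by
$$u_n(t)=\sum_{i+j=n-1}\int_0^tB_s(u_i(s),u_j(s))\,ds.$$
We measure $u_n$ by the operator norm of its differential with respect to $u_0$. After the preliminaries of Section 2, the proof has five steps.

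* In Section 3 we bound the first two Duhamel operators when their inputs are Gaussian.
* In Section 4 we extend these bounds to Lipschitz functions of a Gaussian. Only one term loses a factor $\ell$. It is self-coupled, and it is a frequency shift given by a principal value integral of the spectrum.
* In Section 5 we show that, up to order $\ell^{24/25}$, the spectrum agrees with the Taylor series of $f$. The regularity of $f$ removes the loss at these orders.
* In Section 6 we treat higher orders, using that a frequency shift does not change the spectrum.
* In Section 7 we pass to the exact solution.

Several tools come from elsewhere. Black, Drogin and Hernández [BDH25] replaced diagrams by random matrix bounds for the linear random Schrödinger equation. Tensor flattenings are used as in [DNY22]. The absence of a logarithm is an instance of intrinsic freeness [BBvH23]; we prove it directly in Fock space, a setting also used for matrix concentration in [BKN+26]. The sewing argument is Davie's version [Dav08] of rough path theory [Lyo98], which Gubinelli [Gub12] applied to Duhamel operators. Erasing double edges corresponds to removing regular couples in [DH23a].

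**Conventions.** Implicit constants depend only on $\omega,\gamma,f_{\rm in}$. The exponent $c>0$ may decrease from line to line and may depend on $A$. We take $T$ large in terms of all these quantities. We fix
$$\alpha=\tfrac25,\qquad n_0=\lfloor\ell^{24/25}\rfloor,\qquad n_1=\lfloor\ell^2\rfloor,\qquad Q=4n_1,\qquad\varepsilon=T^{-\kappa/4}.$$

## 2. Resonant sets

This section turns the hypotheses into estimates for lattice sums.

**Definition 2.1.** A momentum $k$ is *low* if $|k|_{\mathcal Z}\le\varepsilon$, and *high* otherwise. A *shell measure at $p$* is a measure on $\Lambda^*$ with weights $N^{-1}T\langle T(\Omega-\tau)\rangle^{-2}$, where $\Omega$ is a phase at $p$ and $|\tau|\le2c_0$. An *admissible measure at $p$* is a shell measure at $p$ or the uniform probability.

**Lemma 2.1.** *(i) For a phase $\Omega$, $|\tau|\le2c_0$ and $0<\rho\le T$,*
$$\operatorname{Av}_k\rho\langle\rho(\Omega-\tau)\rangle^{-2}\lesssim1,\qquad\operatorname{Av}_k\rho\langle\rho(\Omega-\tau)\rangle^{-1}\lesssim\ell. \tag{2.1}$$

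*(ii) An admissible measure at $p$ gives mass $O(T^{-c})$ to any ball of radius $2\varepsilon$. It gives mass $O(T^{-c})$ to $\{|\Theta_y-\tau'|\le T^{-1/2}\}$ if $y$ and $y+p$ are high. For the uniform measure it suffices that $y$ be high, and the same bound holds with $\omega$ in place of $\Theta_y$.*

*(iii) A shell measure gives mass $O(T^{-c})$ to $\{|\Omega-\tau|>\frac12T^{-1/2}\}$.*

*Proof.* If a lattice point lies in one of the sets of (H2) or (H3), its cell lies in the same set with $\eta$ and $r$ increased by $O(1/L)$. These estimates therefore hold for the uniform measure on $\Lambda^*$ when $\eta,r\ge1/T$.

Bounded $\rho$ is trivial. Otherwise, cut $\{|\Omega|\le3c_0\}$ into slices of width $1/\rho$, apply the hypotheses to each slice, and sum. The region $|\Omega|>3c_0$ contributes $O(1/\rho)$ to the first average and $O(1)$ to the second. For (ii) and (iii), take $\rho=T$ and note that $T^{-\kappa/2}/\varepsilon=T^{-\kappa/4}$. ∎

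We will often meet the function
$$\Psi(a)=\int_0^1(1-s)e^{ias}ds=\frac ia+\frac{1-e^{ia}}{a^2}.$$
Its real part has integral $\pi$, and its imaginary part is odd.

**Lemma 2.2.** *Let $\beta>0$ be small enough. Fix the signs of $\Omega$, and let $\|m\|_{C^\beta(\mathbb T^{2d})}\le1$.*

*(i) The image of $m(p,k)dk$ under $\Omega$ has a density $D_m(p,\tau)$ on $|\tau|\le3c_0$, and $\|D_m\|_{C^\beta}\lesssim1$.*

*(ii) If $|\varphi|+|\varphi'|\lesssim\langle\cdot\rangle^{-2}$ and $1\le\rho\le T$, then*
$$\operatorname{Av}_km\,\rho\varphi(\rho\Omega)=D_m(p,0)\textstyle\int\varphi+O(\rho^{-\beta}+T^{-c}).$$
*If $\varphi$ is odd and $|\varphi|+|\varphi'|\lesssim\langle\cdot\rangle^{-1}$, this average is $O(1)$ for $0<\rho\le T$.*

*(iii) The function $\Sigma_m(p)=\int m\,T\Psi(T\Omega)dk$ satisfies $\|\Sigma_m\|_{C^\beta}\lesssim\ell$. It differs from the corresponding lattice average by $O(T^{-c})$.*

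*Proof.* Take a smooth dyadic partition $\chi_r(p,k)$ according to $|\nabla\Omega|\sim r$. By (H2), the critical points in $S$ form a null set, and $m\mapsto D_{m\chi_r}$ has norm $O(r^\kappa)$ from $C^0$ to $C^0$. Differentiating in $(p,\tau)$ and integrating by parts along $\nabla\Omega/|\nabla\Omega|^2$ bounds its norm from $C^1$ to $C^1$ by $O(r^{-C})$. By interpolation, its norm on $C^\beta$ is $O(r^{\kappa(1-\beta)-C\beta})$. This is summable for small $\beta$, which proves (i).

In (ii) and (iii), replacing the average by the integral costs $O(\ell(L^{-\beta}+T/L))$, by (2.1). Now split the integral smoothly at $c_0\le|\Omega|\le2c_0$, with an even cutoff. Near $\Omega=0$, all the claims follow from (i). On the other part, $\rho\varphi(\rho\Omega)$ is $O(1/\rho)$ in the first case of (ii) and $O(1)$ in the second, while $T\Psi(T\Omega)$ is uniformly bounded and Lipschitz. ∎

We fix such a $\beta$ with $f_{\rm in}\in C^\beta$, and define $\int m\,\delta_{\rm D}(\Omega)dk=D_m(p,0)$. Then $\mathcal C$ is a bounded quadratic map on $C^\beta$. This proves Theorem 1.1(i) for small $\delta$, with
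$$f(t)=\sum_{n\ge0}t^nf_n,\qquad\|f_n\|_{C^\beta}\le C^{n+1}. \tag{2.2}$$

## 3. Operator norm estimates

For an interval $I\subset[0,1]$, write $h=|I|$, $\rho=Th$, and
$$B_I=\int_IB_t\,dt,\qquad\mathbb B_I(X,Y,Z)=\iint_{s<t,\ s,t\in I}B_t(B_s(X,Y),Z)\,ds\,dt.$$
Let $g,g'$ be independent centred Gaussian vectors in $\mathcal H$, each with covariance $\mathbb Eg(\xi)g(\xi')=\mathbf 1_{\xi'=-\xi}$. Matrices are measured in operator norm. This section is devoted to the following estimate.

**Proposition 3.1.** *We have*
$$\|B_I(g,\cdot)\|_{L^Q}\lesssim h^\alpha,\qquad\|\mathbb B_I(g,g',\cdot)\|_{L^Q}+\|\mathbb B_I(\cdot,g,g')\|_{L^Q}\lesssim h^{2\alpha}.$$

### 3.1 Flattenings

The kernel of $B_I$ has three indices, or *legs*. That of $\mathbb B_I$ has four legs, attached to two vertices joined by an internal line. For fixed signs it equals $\pm N^{-1}bb'F_I$, where $b,b'$ are the coefficients of the two vertices, $\Omega_1,\Omega_2$ are their phases, and
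$$F_I=T\iint_{s<t,\ s,t\in I}e^{iT(t\Omega_1+s\Omega_2)}ds\,dt,\qquad|F_I|\lesssim\frac{h\rho}{\langle\rho\Omega_1\rangle}\Big(\frac1{\langle\rho\Omega_2\rangle}+\frac1{\langle\rho(\Omega_1+\Omega_2)\rangle}\Big). \tag{3.1}$$
To see the bound, integrate first in $t$ if $\rho|\Omega_1|\ge1$, and by parts in $s$ otherwise. It also holds with $\Omega_1,\Omega_2$ exchanged, so we may number the vertices as we like. Its right side increases with $h$. When seeking a gain $T^{-c}$, we always use it with $h=1$.

A *flattening* is the operator obtained by declaring some legs to be inputs and the others outputs, both sets being nonempty. When a leg changes side we replace $\xi$ by $-\xi$, so that flattenings conserve total momentum. A $2\to2$ flattening of $\mathbb B_I$ is *direct* if both inputs are at the same vertex, and of *exchange* type otherwise.

**Lemma 3.1.** *All flattenings of $B_I$ have norm $O(h^{1/2})$. All flattenings of $\mathbb B_I$ have norm $O(h)$.*

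*Proof.* We fix the signs and work up to transposition. With a single input, different input momenta have orthogonal images. The claim for $B_I$ thus follows from (2.1).

For a $1\to3$ flattening, let $\Omega_1(k)$ be the phase at the input, and $\Omega_2(k')$ the phase at the internal momentum. The squared norm is bounded by the supremum of $C\operatorname{Av}_k\operatorname{Av}_{k'}|F_I|^2$. The same expression bounds the squared Hilbert–Schmidt norm of a direct flattening at fixed total momentum. Where $|\Omega_1|\le c_0$, two applications of (2.1) give $O(h^2)$. Elsewhere $|F_I|\lesssim h$.

An exchange flattening sends $(p,y)$ to $(p-k,y+k)$. Expanding $b$ and $b'$ in Fourier series of their external momenta, we may assume $b=b'=1$. Insert a function $\chi(k)$ on the internal line. At fixed times, up to unitary multipliers, the operator is a convolution in $k$. Its norm is
$$T\sup_{x\in\Lambda}\big|\operatorname{Av}_k\chi(k)e^{ik\cdot x\pm iT(t-s)\omega(k)}\big|. \tag{3.2}$$
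In particular, the strip $|t-s|\lesssim1/T$ contributes $O(h)$.

Decompose the rest of the time triangle into Whitney squares. For each dyadic $\nu\ge1$ there are $O(Th/\nu)$ squares of side $\nu/T$ on which $T|t-s|\sim\nu$. Given a square, take a smooth $\chi$ which vanishes where $|\det\nabla^2\omega|\le r/2$ and equals $1$ where $|\det\nabla^2\omega|\ge r$.

By Poisson summation and stationary phase, (3.2) is $O(Tr^{-C}\nu^{-3/2})$. Here all periodic images but one are nonstationary, since $L\gg T$. With $1-\chi$ in place of $\chi$, the integral over the square is the composition of a $1\to2$ and a $2\to1$ flattening. By (H2), their squared norms are $O((\nu/T)(r^\kappa+\nu^{-1}))$ and $O(\nu/T)$.

Take for $r$ a small negative power of $\nu$. The square then contributes $O((\nu/T)\nu^{-c_1})$, where $c_1>0$ depends only on $\omega$. The sum over all squares is $O(h)$. ∎

We also record that, for a $1\to3$ flattening, or a direct flattening at high total momentum,
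$$\operatorname{Av}_k\operatorname{Av}_{k'}|F_I|^2\mathbf 1_{|\Omega_1|>c_0}\lesssim T^{-c}. \tag{3.3}$$
Indeed, on this set $|F_I|\lesssim\langle T\Omega_2\rangle^{-1}+\langle T(\Omega_1+\Omega_2)\rangle^{-1}$. If the internal momentum is high, Lemma 2.1(ii) gives the gain in $k'$. In the $1\to3$ case, it is low only for a proportion $O(T^{-c})$ of the $k$.

### 3.2 Partners

**Definition 3.1.** Two momenta $k,k'$ *resonate* if $|\pm\omega(k)\pm\omega(k')\pm\omega(k+k')|\le T^{-1/2}$ for some signs. Given a list $\mathcal Y$ of momenta, $k'$ is a *partner of $k$ relative to $\mathcal Y$* if $|k'-y|_{\mathcal Z}>2\varepsilon$ for all $y\in\mathcal Y$, and one of the following holds:

* (low) $k+k'$ is low;
* (high) $k$ and $k'$ resonate, and $k+k'+y$ is low for every $y\in\mathcal Y$ which resonates with $k$.

**Lemma 3.2.** *(i) Given $k,k_1,\dots,k_n$, at most three of the $k_j$ are partners of $k$ relative to the other $k_i$.*

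*(ii) Let $\#\mathcal Y\le Q^2$. The set of $k$ for which $p-k$ is not a partner of $k$ has mass $O(T^{-c})$ under any shell measure at $p$ with $|\tau|\le\frac12T^{-1/2}$. If $p$ is low, this holds for every admissible measure. The roles of $k$ and $p-k$ may be exchanged.*

*Proof.* Two low partners would satisfy $|k_i-k_j|_{\mathcal Z}\le2\varepsilon$, which is excluded. If $k_1,k_2,k_3$ were high partners, then $k+k_1+k_2$ and $k+k_1+k_3$ would be low. Thus $|k_2-k_3|_{\mathcal Z}\le2\varepsilon$, again a contradiction.

In (ii), the separation condition fails on $O(Q^2)$ balls of radius $2\varepsilon$. For low $p$ there is nothing else to check. Otherwise, $k$ and $p-k$ resonate outside the set of Lemma 2.1(iii). By (H1), any $y$ resonating with $k$ is high. If $y+p$ is also high, Lemma 2.1(ii) bounds the mass of the $k$ which resonate with $y$. Sum over $y\in\mathcal Y$. ∎

### 3.3 Proof of Proposition 3.1

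Let $\mathbf M$ be one of the three matrices, and let $j\in\{1,2\}$ be its number of Gaussian legs. Identify the Gaussian $L^2$ space with the symmetric Fock space, with one species of particles for $g$ and one for $g'$. Multiplication by $g(\xi)$ is the sum of an annihilation operator at $\xi$ and a creation operator at $-\xi$.

Let $\|\mathbf M\|_{\rm F}$ be the norm of $\mathbf M$ on $\mathbb C^\Xi\otimes\text{Fock}$, compressed to at most $Q$ particles of each species. Then
$$\mathbb E\|\mathbf M\|^Q\le\mathbb E\operatorname{tr}(\mathbf M^*\mathbf M)^{Q/2}\le2N\|\mathbf M\|_{\rm F}^Q.$$
Since $(2N)^{1/Q}\le2$, it suffices to bound $\|\mathbf M\|_{\rm F}$.

Choosing creation or annihilation on each Gaussian leg splits $\mathbf M$ into $2^j$ terms. Each term corresponds to a flattening $V$ and shifts the particle numbers by fixed amounts. Between symmetric vectors $\psi,\psi'$ with fixed particle numbers, its matrix element is
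$$\sqrt{nn'}\,\big(\psi',(V\otimes1)\psi\big).$$
Here $1$ acts on the spectator particles, $n$ is the number of ways to choose the annihilated particles in $\psi$, and $n'$ is the number of ways to choose the created particles in $\psi'$. In particular $\sqrt{nn'}\le Q$.

On the output side we construct a set $G$ of configurations such that:

* (a) for any configuration, only $O(1)$ of the $n'$ choices of created particles put it in $G$;
* (b) $\|\mathbf 1_{G^c}(V\otimes1)\|\lesssim T^{-c}$.

By symmetry of $\psi'$, (a) gives $\|\mathbf 1_G\psi'\|^2\lesssim\|\psi'\|^2/n'$. The transposed construction treats the input side. With Lemma 3.1, this yields
$$\|\mathbf M\|_{\rm F}\lesssim\min\big(h^{j/2}+QT^{-c},\,Qh^{j/2}\big)\lesssim h^{j\alpha},$$
where we use the first bound if $h\ge Q^{-10}$ and the second otherwise.

If no particle is created, $G$ is everything. In the other cases, we fix the spectators to prove (b). Unless stated otherwise, a particle is tested for being a partner relative to the spectators of its species. Let $k_0$ be the momentum of the output matrix index.

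**One created particle.** Let $G$ be the set where this particle is a partner of $k_0$. Lemma 3.2(i) gives (a).

For a $1\to2$ flattening, (b) is Lemma 3.2(ii). For a direct flattening we estimate the Hilbert–Schmidt norm at total momentum $p$, with $\Omega_1$ the output phase. If $p$ is high, discard $|\Omega_1|>c_0$ by (3.3), sum over the input by (2.1), and apply Lemma 3.2(ii). If $p$ is low, then $|F_I|\lesssim1$ by (H1), and we apply that lemma to the uniform measure.

For an exchange flattening $(p,y)\mapsto(p-k,y+k)$ we use Schur's test. Row and column sums are $O(\ell)$ by (2.1). It is therefore enough to prove $\operatorname{Av}_k|F_I|\mathbf 1_{G^c}\lesssim T^{-c}$ at fixed input. Let $\Omega_1$ be the phase at $p$. Slicing according to $|T\Omega_1-i|\le1$, $i\in\mathbb Z$, bounds the measure $N^{-1}T\langle T\Omega_1\rangle^{-1}$ on $|\Omega_1|\le c_0$ by shell measures of total weight $O(\ell)$. Elsewhere it is bounded by a multiple of the uniform measure.

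If $p+y$ is low, $G^c$ is covered by $O(Q)$ balls of radius $2\varepsilon$, and we are done. If $p+y$ is high, the whole sum is small:

* On $|\Omega_1|>c_0$, use (2.1) for $\Omega_2$, and Lemma 2.1(ii) for $\Omega_1+\Omega_2=\pm\Theta_{p+y}(k-p)+\text{const}$.
* On $|\Omega_1|\le c_0$ with $y$ low, (H1) gives $|\Omega_2|,|\Omega_1+\Omega_2|\ge c_0$.
* On $|\Omega_1|\le c_0$ with $y$ high, both $\Omega_2$ and $\Omega_1+\Omega_2$ equal $\pm\Theta_y+\text{const}+O(1/T)$ on each slice. Lemma 2.1(ii) applies.

**Two created particles.** Call their momenta $k_1,k_2$. The flattening is $1\to3$. By (3.3) and Lemma 2.1(iii), we may assume $|\Omega_1|\le\frac12T^{-1/2}$. Then $N^{-2}|F_I|^2$ is bounded by iterated products of two shell measures, to each of which Lemma 3.2(ii) applies. This gives (b) for both of the following sets.

If the second vertex produces $k_0$ and $k_2$, we require that $k_2$ be a partner of $k_0$, and that $k_1$ be a partner of $k_0+k_2$. There are at most nine choices.

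If the second vertex produces $k_1$ and $k_2$, we require that each be a partner of the other. We also require that $k_1+k_2$ be a partner of $k_0$, relative to all sums of one spectator of each species. By Lemma 3.2(i), the allowed choices are the edges of a bipartite graph with degrees at most three and without four disjoint edges. Their number is bounded. ∎

## 4. Lipschitz estimates

A *field* is a polynomial map $X:\mathcal H\to\mathbb C^\Xi$ which commutes with lattice translations and satisfies $\mathbb EX(u_0)=0$. Fields are always evaluated at $u_0$. For $0\le n\le n_1$, set
$$\|X\|_n=\|DX\|_{L^{Q/n}},\qquad[X,Y](\xi)=\mathbb E\,X(-\xi)Y(\xi),$$
with $Q/0=\infty$.

By translation invariance, expectations vanish unless the total momentum is zero. Since $b$ vanishes on the zero mode, $B_t$, $B_I$ and $\mathbb B_I$ map fields to fields. In particular, each $u_n(t)$ is a field.

For a function $W$ on $\Xi$, define the multiplier
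$$P_I[W](\xi)=-4i\sigma h\sum_{\sigma_1,\sigma_2}\operatorname{Av}_{k_1}\sigma_1|b|^2\rho\operatorname{Im}\Psi(\rho\Omega)\,W(\xi_2).$$
If $W$ is even in $\xi$, then $P_I[W]$ is odd. Lemmas 2.1 and 2.2(ii) give
$$\|P_I[W]\|_\infty\lesssim h\ell\|W\|_\infty,\qquad\|P_I[W]\|_\infty\lesssim h\|W\|_{C^\beta}. \tag{4.1}$$
We subtract this frequency shift from the second Duhamel operator:
$$\mathbb B'_I(X,Y,Z)=2\mathbb B_I(X,Y,Z)-\tfrac12P_I\big[[Y,Z]\big]X-\tfrac12P_I\big[[X,Z]\big]Y.$$

**Proposition 4.1.** *As long as all indices are at most $n_1$,*
$$\|B_I(X,Y)\|_{i+j+1}\lesssim h^\alpha\|X\|_i\|Y\|_j,\qquad\|\mathbb B'_I(X,Y,Z)\|_{i+j+l+2}\lesssim h^{2\alpha}\|X\|_i\|Y\|_j\|Z\|_l.$$

### 4.1 Gaussian comparison

We use the Maurey–Pisier inequality [Pis86, Theorem 2.2]. If $F$ is a polynomial with values in a finite-dimensional normed space, $u_0'$ is an independent copy of $u_0$ and $1\le q<\infty$, then
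$$\|F(u_0)-\mathbb EF(u_0)\|_{L^q}\le\tfrac\pi2\|DF(u_0)u_0'\|_{L^q}.$$

**Lemma 4.1.** *Let $\mathcal T$ be a deterministic linear, respectively bilinear, map into a finite-dimensional normed space. For $1\le q<\infty$ and $i,j\le n_1$,*
$$\|\mathcal TX\|_{L^q}\lesssim\|DX\|_{L^q}\|\mathcal Tg\|_{L^q}, \tag{4.2}$$
$$\|\mathcal T(X,Y)-\mathbb E\mathcal T(X,Y)\|_{L^{Q/(i+j+2)}}\lesssim\|X\|_i\|Y\|_j\|\mathcal T(g,g')\|_{L^Q}. \tag{4.3}$$

*Proof.* Since $\mathbb C^\Xi=\mathcal H\oplus i\mathcal H$, we may assume that the fields take values in $\mathcal H$. Given $u_0$, the Gaussian vector $DX\,u_0'$ has covariance at most that of $C\|DX\|g$. In law, the latter vector is the former plus an independent centred Gaussian. Jensen's inequality and the Maurey–Pisier inequality give (4.2).

For (4.3), the differential is $\mathcal T(DX\,u_0',Y)+\mathcal T(X,DY\,u_0')$. The same comparison and Hölder's inequality bound the first term by $C\|X\|_i\|\mathcal T(g,Y)\|_{L^{Q/(j+2)}}$. Now apply (4.2) to $Y$ at fixed $g$. The second term is symmetric. ∎

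Taking for $\mathcal T$ a coordinate gives, for $i,j\le n_1$,
$$\|X(\xi)\|_{L^4}\lesssim\|X\|_i,\qquad|\mathbb EX(\xi)Y(\xi')|\lesssim\|X\|_i\|Y\|_j. \tag{4.4}$$

### 4.2 Self-coupled terms and proof of Proposition 4.1

**Lemma 4.2.** *We have $\mathbb E\mathbb B_I(X,Y,\cdot)=0$. The matrix $\mathbb E\mathbb B_I(\cdot,Y,Z)$ is the multiplier*
$$-\sigma h\sum_{\sigma_1,\sigma_2}\operatorname{Av}_{k_1}\sigma_1|b|^2\rho\Psi(\rho\Omega)\,[Y,Z](\xi_2), \tag{4.5}$$
*up to an error of norm $O(\min(h,T^{-c}))\|Y\|_j\|Z\|_l$. This error only mixes the two signs at each momentum.*

*Proof.* The first claim holds because $B_s(X,Y)$ is centred. For the second, let $Z$ have index $\xi_2$. Translation invariance forces the indices of $Y$ and of the free input to be $\xi_2'=(-k_2,\sigma_2')$ and $\xi'=(k,\sigma')$. The two phases are
$$\Omega_1=\omega(\xi)-\omega(\xi_1)-\omega(\xi_2),\qquad\Omega_2=\omega(\xi_1)-\omega(\xi')-\omega(\xi_2').$$
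If $\sigma'=\sigma$ and $\sigma_2'=-\sigma_2$, then $\Omega_2=-\Omega_1$ and $F_I=h\rho\Psi(\rho\Omega_1)$. This gives (4.5).

If exactly one of these sign conditions fails, then $|\Omega_1+\Omega_2|\ge2c_0$. If both fail, then $|\Omega_1-\Omega_2|\ge2c_0$ and $\Omega_1+\Omega_2=2\omega(\xi)-2\omega(\xi_2)$. In either case one phase has modulus at least $c_0$. Then (3.1) gives $|F_I|\lesssim h$, and Lemma 2.1 gives $\operatorname{Av}|F_I|\lesssim T^{-c}$. We conclude by (4.4). ∎

*Proof of Proposition 4.1.* The differential of $B_I(X,Y)$ is $B_I(\cdot,Y)DX+B_I(X,\cdot)DY$. Apply (4.2), Proposition 3.1 and Hölder's inequality.

The differential of $\mathbb B_I(X,Y,Z)$ is
$$\mathbb B_I(\cdot,Y,Z)DX+\mathbb B_I(\cdot,X,Z)DY+\mathbb B_I(X,Y,\cdot)DZ.$$
The fluctuations of these three matrices are bounded by (4.3) and Proposition 3.1. Their means are given by Lemma 4.2. In (4.5), the part containing $\operatorname{Re}\Psi$ is $O(h)$ by (2.1). The part containing $\operatorname{Im}\Psi$ is $\frac14P_I[[Y,Z]]$, which has been subtracted. ∎

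### 4.3 Local expansion of the series

Let $n_*$ be $n_0$ or $n_1$, and let $\zeta$ be a formal variable. All series are taken modulo $\zeta^{n_*+1}$. Set
$$U(t)=\sum_n\zeta^nu_n(t),\qquad W(t)=[U(t),U(t)]=\sum_n\zeta^nW_n(t).$$
For $1\le R\le2$ we use the seminorms $\|U\|_R=\sum R^n\|u_n\|_n$ and $\|W\|_R=\sum R^n\|W_n\|_\infty$. We omit $R$ when it is fixed. The multilinear bounds above hold for these seminorms. Moreover $\|U(0)\|=1$, $W$ is even, and $\dot U=\zeta B_t(U,U)$.

Write $U_s=U(s)$, and define
$$\Gamma_I(s)=2\zeta^2\mathbb B_I(U_s,U_s,U_s)=\zeta^2\mathbb B_I'(U_s,U_s,U_s)+\zeta^2P_I[W(s)]U_s. \tag{4.6}$$
For $I=[s,t]$, define the remainder $\mathcal R_I$ by
$$U_t-U_s=\zeta B_I(U_s,U_s)+\Gamma_I(s)+\mathcal R_I. \tag{4.7}$$

**Lemma 4.3.** *Let $K\ge1$, and let $\|U\|\le4$ on an interval $J$. Write $w=K|I|^\alpha$. Suppose that, for $I\subset J$ with $w\le1$ and $s,s'\in J$ with $|s-s'|\le|I|$,*
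$$\|\Gamma_I(s)\|\lesssim w^2,\qquad\|\Gamma_I(s')-\Gamma_I(s)\|\lesssim w^2(\|U_{s'}-U_s\|+w).$$
*Then $\|\mathcal R_I\|\lesssim w^3$ for all $I\subset J$ with $w\le w_0$, where $w_0>0$ is a constant.*

*Proof.* At fixed $T$ we have $\mathcal R_I=O(|I|^2)$. Hence $\|\mathcal R_I\|\le C_1w^3$ on very short intervals, for any given $C_1$. We propagate this bound by doubling the length.

Let $I'=[s,s']$ and $I''$ be the two halves of $I$, let $w=K|I'|^\alpha$, and put $\Delta=U_{s'}-U_s$. Splitting the time triangle gives
$$\mathcal R_I-\mathcal R_{I'}-\mathcal R_{I''}=2\zeta B_{I''}\big(\Gamma_{I'}(s)+\mathcal R_{I'},U_s\big)+\zeta B_{I''}(\Delta,\Delta)+\Gamma_{I''}(s')-\Gamma_{I''}(s).$$
If $C_1w_0\le1$, then $\|\mathcal R_{I'}\|\le w^2$ and $\|\Delta\|\lesssim w$. The right side is then at most $C_2w^3$, with $C_2$ independent of $C_1$. Since $3\alpha>1$, we can choose $C_1$ such that $2C_1+C_2\le2^{3\alpha}C_1$. ∎

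By Proposition 4.1 and the first bound in (4.1), the trilinear map $\mathbb B_I$ has norm $O(h^{2\alpha}+h\ell)$. The lemma therefore always applies with $K=\ell^\alpha$. By continuity, if $\|U_s\|\le3$, $I=[s,s+h]$ and $h\ell$ is small, then $\|U\|\le4$ on $I$ and
$$\|\mathcal R_I\|\lesssim(h\ell)^{6/5},\qquad\|U_{s+h}-U_s\|\lesssim h^\alpha+h\ell. \tag{4.8}$$

## 5. Diagrammatic

In this section $n_*=n_0$ and $R=2$. Put $f^\zeta(t)=\sum\zeta^{2n}t^nf_n$. By (2.2), for small $\delta$ this series and its first two time derivatives are bounded in $C^\beta$ on $[0,\delta]$. Our goal is the following comparison.

**Proposition 5.1.** *If $\|U\|\le3$ on $[0,t_*]$, with $t_*\le\delta$, then $\|W(t)-f^\zeta(t)\|\lesssim T^{-c}$ on $[0,t_*]$.*

### 5.1 Diagrams and their basic bound

**Definition 5.1.** A *diagram* of order $n$ is a connected multigraph with $n$ vertices of degree three and two external half-edges. We require that the *closed graph*, obtained by joining the external half-edges, has no bridge.

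Each half-edge has an index $\xi$ with a prescribed sign, and the two halves of an edge have opposite indices. Momenta sum to zero at each vertex, and the external momenta are $\pm p$. Let $\Omega_v$ be the sum of $\omega(\xi)$ over the half-edges at $v$. The *amplitude* is
$$\Big(\frac TN\Big)^{n/2}\sum_{\text{momenta}}\ \prod_vb_v\int_{[0,1]^n}\prod_v\psi_v(t_v)e^{iTt_v\Omega_v}\prod_e\theta_e\,dt. \tag{5.1}$$
Here $b_v$ is a $C^\beta$ function of the momenta at $v$, and $\psi_v$ has bounded variation and is supported in $[0,1]$. For an edge $e=vw$, the factor $\theta_e$ is $1$, $\mathbf 1_{t_v>t_w}$ or $\mathbf 1_{t_w>t_v}$.

The *size* of the diagram is $\prod_v\|b_v\|_{C^\beta}\|\psi_v\|_{BV}$. A quantity is *negligible* if it is at most $T^{-c}\ell^{Cn}$ times the size, with $c,C$ independent of $n$.

In Sections 5.1 and 5.2 we assume that $p$ is high and $n\le\ell$. We normalize all $b_v,\psi_v$ to have norm one.

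**Time integrals.** Expand each step function in the Fourier series $\sum_jO(\langle j\rangle^{-1})e^{i\pi j(t_v-t_w)}$ on $[-1,1]$. The partial sums are uniformly bounded. Truncation at $|j|\le T^{4n}$ has $L^2$ error $O(T^{-2n})$, so its cost is negligible. After integration in time, each vertex contributes at most
$$C\sqrt T\,\Big\langle T\Omega_v+\pi\sum_{e\ni v}\pm j_e\Big\rangle^{-1}.$$

Call an index *large* if $|j|>c_0T/10$, and *small* otherwise. At a cost $\ell^{Cn}$, fix the set of edges with large index and the values of the small indices. A vertex with no large index is called *resonant*. It has weight
$$w_v=\sqrt T\langle T(\Omega_v-\tau_v)\rangle^{-1},\qquad|\tau_v|\le c_0.$$
For the other vertices we put $w_v=1$. They form *clusters*, connected by edges with large index.

In a cluster of $r\ge2$ vertices, choose a spanning tree and fix the other indices. Sum the tree indices from the leaves, using
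$$\sum_{j\text{ large}}\frac1{|j|\langle x+\pi j\rangle\langle y-\pi j\rangle}\lesssim\frac{\ell^2}{T\langle x+y\rangle}.$$
Up to $\ell^{Cr}$, the cluster contributes
$$T^{1-r/2}\Big\langle T\Big(\sum_{v\text{ in the cluster}}\Omega_v-\tau'\Big)\Big\rangle^{-1}\le1, \tag{5.2}$$
where $\tau'$ does not depend on the momenta.

**Momentum sums.** A connected bridgeless cubic graph is 2-connected. We use the following theorem of [LEC67]: given an edge of a 2-connected graph, the vertices can be ordered so that the ends of this edge are first and last, and every other vertex has an earlier and a later neighbour.

Apply this to the closing edge, and orient the edges upwards, with $p$ entering at the first vertex. Every vertex is then a *split* (one edge in, two out) or a *merge* (two in, one out). There are $n/2$ of each.

One outgoing momentum at each split gives a system of free variables. In these variables, $\mu_+=N^{-n/2}\prod_{\rm splits}w_v^2$ is an iterated product of admissible measures. The same is true of $\mu_-=N^{-n/2}\prod_{\rm merges}w_v^2$ in the reverse order. Both have mass at most $C^n$. For any set $E$ of momenta,
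$$N^{-n/2}\sum_E\prod_vw_v\le\mu_+(E)^{1/2}\mu_-(E)^{1/2}. \tag{5.3}$$
Thus $E$ can be discarded if either measure gives it mass $O(C^nT^{-c})$.

This applies to the set where a given edge is low. Indeed, the edges not carrying free variables form a spanning tree, so every edge momentum has coefficients $0,\pm1$ in these variables and $p$. If it depends on a free variable, the last such variable is confined to $O(1)$ balls of radius $\varepsilon$. Otherwise it equals $\pm p$, since there is no bridge, and it is high.

### 5.2 Reduction of diagrams

**Lemma 5.1.** *A diagram without a double edge is negligible.*

*Proof.* Let $w$ be the first merge. Its incoming edges come from two distinct splits $v'<v$. Let $y$ and $k$ be their respective momenta, and let $p_v$ be the momentum entering $v$. We take $k$ as the free variable of $v$. Then $y$, $p_v$ and $\Omega_{v'}$ are determined by earlier variables.

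The splits before $v$ form a tree, of which $y$ and $p_v$ label two distinct leaves. Hence $y+p_v$ is either $p$ or a nonconstant form with coefficients $0,\pm1$. As above, we may assume that $y$, $y+p_v$ and the momentum $y+k$ leaving $w$ are high. Note that $\Omega_w=\pm\Theta_y(k)\pm\omega(y)$.

Suppose that $w$ is resonant. The set $|\Omega_w-\tau_w|\le T^{-1/2}$ is small for $\mu_+$, by Lemma 2.1(ii) at $v$. Its complement is small for $\mu_-$, by Lemma 2.1(iii).

If $w$ lies in a cluster of at least three vertices, (5.2) gains $T^{-1/2}$. For a cluster $\{w,w'\}$ it gains $T^{-1/2}$ unless $|\Omega_w+\Omega_{w'}-\tau'|\le T^{-1/2}$. Lemma 2.1(ii) shows that this last set is small in each of the three possible cases:

* If $w'=v'$, use $\mu_+$ at $v$, as before.
* If $w'=v$, the variable $k$ is uniform under $\mu_+$, and $\Omega_w+\Omega_v=\pm\Theta_{y+p_v}(k-p_v)+\text{const}$.
* If $w'$ follows $w$, use $\mu_-$. The variable of $w$ is uniform, while $\Omega_{w'}$ and the high momentum of $ww'$ are already fixed. ∎

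**Lemma 5.2.** *Suppose that $v,w$ are joined by a double edge. Erase them and fuse their two remaining edges. Up to a negligible error, the amplitude is a sum of $O(1)$ amplitudes on the new graph, each of size $O(\ell)$. The supports of the remaining $\psi$ do not grow. The new amplitudes vanish if $\psi_v\psi_w=0$ almost everywhere.*

When $n=2$, the new amplitude is simply a number.

*Proof.* By linearity, assume that the double edge carries the factor $\mathbf 1_{t_v>t_w}$. Let $p'$ be the momentum of the fused edge, and $m=b_vb_w$. The two vertices contribute $\psi_v(t_v)\psi_w(t_w)$ times
$$\mathbf 1_{t_v>t_w}\,T\operatorname{Av}_km(p',k)e^{iT(t_v\Omega_v+t_w\Omega_w)}. \tag{5.4}$$
Depending on the signs, $\Omega_v+\Omega_w$ is $0$ or $\pm2\omega(p')$. In the first case, replace (5.4) by $\Sigma_m(p')\delta_{\rm D}(t_v-t_w)$. In the second, replace it by zero.

In the first case, we then integrate $\psi_v\psi_w$ against at most two step functions. This gives primitives of $\psi_v\psi_w$ at the neighbouring times, possibly multiplied by a step function of their difference. With Lemma 2.2(iii), the result has the stated form.

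It remains to bound the error. Expand all other step functions as in Section 5.1. Let $j,j'$ be the indices of the two edges being fused, with index zero on an edge without a step function. Let $\mathrm{Err}(j,j',p')$ be the integral of the replacement error against
$$\tilde\psi_v(t_v)\tilde\psi_w(t_w)=\psi_v(t_v)\psi_w(t_w)e^{i\pi(jt_v+j't_w)}.$$
We apply Section 5.1 to the new graph. Its fused edge now carries one index at each end, and the weight $|\mathrm{Err}|/(\langle j\rangle\langle j'\rangle)$. The two ends are distinct, since there is no bridge.

Put $a=T\Omega_v+\pi j$ and $a'=T\Omega_w+\pi j'$. Functions of bounded variation are superpositions of indicators of intervals. As in (3.1), the double time integral is therefore bounded by a constant times each of
$$\frac1{\langle a\rangle},\qquad\frac1{\langle a'\rangle},\qquad\frac1{\langle a+a'\rangle}\Big(\frac1{\langle a\rangle}+\frac1{\langle a'\rangle}\Big). \tag{5.5}$$

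*Some index is large.* A large end index makes its vertex part of a cluster, possibly with $r=1$. Summing this index turns the factor in (5.2) into $T^{-r/2}\ell^2$. One large index thus gains $T^{-1/2}$. Two large indices gain $T^{-1}$, whether or not they meet the same cluster. By (5.5) and Lemma 2.1, $|\mathrm{Err}|\lesssim\ell$ in the first situation, and $|\mathrm{Err}|\lesssim T(T^{-c}+\mathbf 1_{p'\text{ low}})$ in the second. Both contributions are negligible.

*Both indices are small.* Now $|\mathrm{Err}|\lesssim\ell\langle a+a'\rangle^{-1}$. If $\Omega_v+\Omega_w\ne0$, this is $O(\ell/T)$. Otherwise $a+a'=\pi(j+j')$, and the indices with $\max(|j|,|j'|)>J$ contribute $O(\ell J^{-1/2})$ to the weighted sum.

For the remaining indices, put
$$\Phi(s)=\int\tilde\psi_v(t+s)\tilde\psi_w(t)\,dt,\qquad\Phi_1(s)=\mathbf 1_{[0,1]}(s)\big(\Phi(s)-(1-s)\Phi(0)\big).$$
The function $\Phi_1$ is continuous and vanishes at $0$, and $\Phi_1''$ is a measure of mass $O(J^2)$. Hence $\varphi(a)=\int\Phi_1(s)e^{ias}ds$ satisfies $|\varphi|+|\varphi'|\lesssim J^2\langle a\rangle^{-2}$ and $\int\varphi=0$. By Lemma 2.2,
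$$\mathrm{Err}=\operatorname{Av}_km\,T\varphi(T\Omega_v)+O(T^{-c})=O(J^2T^{-c}).$$
Taking for $J$ a small power of $T$ finishes the proof. ∎

### 5.3 Proof of Proposition 5.1

Let $I=[t,t+h]\subset[0,t_*]$ with $h\ell$ small, and write $U=U(t)$. By (4.7) and (4.8),
$$\begin{aligned}W(t+h)-W(t)={}&2\zeta\operatorname{Re}[U,B_I(U,U)]+\zeta^2[B_I(U,U),B_I(U,U)]\\&+4\zeta^2\operatorname{Re}[U,\mathbb B_I(U,U,U)]+O\big((h\ell)^{6/5}\big),\end{aligned} \tag{5.6}$$
where real parts are taken coefficientwise. We claim that, up to $O(T^{-c})$, these moments may be computed by Wick's rule as though $U$ were Gaussian.

**High external momentum.** Expand each $u_n$ in binary trees, and apply Wick's formula to $u_0$. Disconnected graphs do not occur, since $p\ne0$. A bridge has zero momentum and makes a factor $b$ vanish. At order $n\le n_0$ we obtain at most $\ell^{Cn}$ diagrams, of size at most $C^n$. Since $\ell^{Cn_0}=T^{o(1)}$, negligible diagrams contribute $O(T^{-c})$ in total.

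The vertices coming from $U$ are *past* vertices, with $\psi_v=\mathbf 1_{[0,t]}$. The one or two others are *future* vertices, with $\psi_v=\mathbf 1_I$. By Lemmas 5.1 and 5.2, a diagram is negligible unless all its vertices can be erased in pairs of the same kind. This is impossible for the cubic term, which has one future vertex.

In a quartic term, the pairings which divide the four copies of $U$ into two groups of two give exactly Wick's rule. Those which isolate one copy sum to zero, since $U$ is centred. In all other pairings, the past vertices form a connected graph with four outgoing edges. Erasing two past vertices preserves this property. The two future vertices therefore never become joined by a double edge, and the diagram is negligible.

**Low external momentum.** By (H1), every phase at $\xi$ has modulus at least $4c_0$. The kernels of $B_I(\cdot,\cdot)(\xi)$ and $\mathbb B_I(\cdot,\cdot,\cdot)(\xi)$ then have Hilbert–Schmidt norm $O(T^{-c})$, the latter by (3.3). The $L^Q$ norm of a Hilbert-valued bilinear form in $g,g'$ is at most $CQ$ times its Hilbert–Schmidt norm.

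Thus (4.3) gives $B_I(U,U)(\xi)=O(T^{-c})$ in $L^2$. This disposes of the first two terms of (5.6), whose Wick values are also $O(T^{-c})$. Next consider the centred variable
$$\mathbb B_I(U,U,U)(\xi)-2\big(\mathbb E\mathbb B_I(\cdot,U,U)\big)U(\xi).$$
Its differential consists of the rows of index $\xi$ of the fluctuating matrices in the proof of Proposition 4.1, multiplied by $DU$. By (4.3) and the Maurey–Pisier inequality, this variable is $O(T^{-c})$ in $L^2$. This proves the claim.

**The Gaussian terms.** Wick's rule for the second term of (5.6) involves two phases with the same momenta. If their signs differ, their sum or difference has modulus at least $2c_0$, and the contribution is $O(\ell/T)$. If their signs agree, the time factor is
$$T\Big|\int_Ie^{iTs\Omega}ds\Big|^2=2h\rho\operatorname{Re}\Psi(\rho\Omega).$$
The third term is computed by Lemma 4.2. Each term has two nonzero Wick pairings, and we find
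$$W(t+h)=W(t)+\zeta^2h\,\mathcal C_\rho(W(t))+O\big((h\ell)^{6/5}+T^{-c}\big). \tag{5.7}$$
Here $\mathcal C_\rho$ is (1.3) with $\pi\int\delta_{\rm D}(\Omega)\,dk_1$ replaced by $\operatorname{Av}_{k_1}\rho\operatorname{Re}\Psi(\rho\Omega)$.

By (2.1), $\mathcal C_\rho$ is a uniformly bounded quadratic map for the supremum norm. By Lemma 2.2(ii), $f^\zeta$ satisfies the recursion (5.7) with error $O(h(h+\rho^{-\beta}+T^{-c}))$. Take equal steps $h\sim T^{-c/2}$, where $c\le1$ is the exponent in (5.7). The discrete Grönwall inequality proves the proposition. Times shorter than one step are covered by (4.8). ∎

## 6. Convergence of the series

We now remove the a priori assumption of Proposition 5.1 and pass to higher orders.

**Proposition 6.1.** *If $\delta$ is small enough, then for all $t\le\delta$ the conclusion of Proposition 5.1 holds, and*
$$\|u_n(t)\|_n\le4(2/3)^n\qquad(0\le n\le n_1).$$

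### 6.1 Low orders

Take $n_*=n_0$ and $R=2$, and suppose that $\|U\|\le2$ on $[0,t_*]$. Write $W=f^\zeta+(W-f^\zeta)$. By (4.1) and Proposition 5.1, for $|s-s'|\le h=|I|$,
$$\|P_I[W(s)]\|\lesssim h,\qquad\|P_I[W(s')-W(s)]\|\lesssim h(h+T^{-c}). \tag{6.1}$$
If $h\ge\ell^{-5}$, the last bound is $O(h^{3\alpha})$. If $h\le\ell^{-5}$, we use instead
$$\|P_I[W(s')-W(s)]\|\lesssim h\ell\|U_{s'}-U_s\|\le h^{2\alpha}\|U_{s'}-U_s\|.$$
By (4.6) and Proposition 4.1, Lemma 4.3 now applies with $K=1$. It gives $\|U(t)-U(0)\|\le Ct^\alpha$ for small $t$, with $C$ independent of $A$.

Choose $\delta\le1/4$ so that $\delta^\alpha\le w_0$ and $C\delta^\alpha\le1/2$. By continuity, $\|U\|\le2$ on all of $[0,\delta]$. Proposition 5.1 and (6.1) therefore hold on this interval.

### 6.2 High orders and proof of Proposition 6.1

Take $n_*=n_1$ and $h=\ell^{-3/2}$. As in the Cauchy–Kovalevskaya theorem, we let the radius decrease in time, and set $R_j=2e^{-jh}$. Let $x_j$ and $y_j$ be the norms, at radius $R_j$, of the parts of $U(jh)$ and $W(jh)$ of order greater than $n_0$. Initially $x_0=y_0=0$.

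Suppose that $x_j\le1$. Then $\|U(jh)\|_{R_j}\le3$, so (4.8) applies on $I=[jh,(j+1)h]$. Since $h^\alpha=(h\ell)^{6/5}=\ell^{-3/5}$, the increment of $U$ over $I$ is
$$\Delta=\zeta^2P_I[W]U+O(\ell^{-3/5}).$$
We use (6.1) for the low orders of $W$, and (4.1) for the others. This gives
$$\|\Delta\|\lesssim\ell^{-3/5}+\ell^{-1/2}y_j,\qquad\|\Delta\|\lesssim\ell^{-1/2}.$$

The increment of $W$ is $[U,\Delta]+[\Delta,U]+[\Delta,\Delta]$. Because $P_I[W]$ is odd in $\xi$,
$$[U,P_I[W]U]+[P_I[W]U,U]=0.$$
The increment of $W$ is therefore $O(\ell^{-3/5})$. Passing from $R_j$ to $R_{j+1}$, we obtain
$$y_{j+1}\le e^{-n_0h}\big(y_j+C\ell^{-3/5}\big),\qquad x_{j+1}\le e^{-n_0h}\big(x_j+C\ell^{-3/5}+C\ell^{-1/2}y_j\big).$$
As $n_0h\sim\ell^{-27/50}$, summing the geometric series gives $y_{j+1}\lesssim\ell^{-3/50}$, and then $x_{j+1}\lesssim\ell^{-1/50}$. This closes the induction.

Finally, $R_j\ge3/2$ for $jh\le\delta$, and $\|U\|_{R_j}\le4$ on each step. Proposition 6.1 follows. ∎

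## 7. Exact solution and final comparison

We complete the proof of Theorem 1.1. Here the exponents in $T^C$ may depend on $A$.

### 7.1 The remainder

Let $v=\sum_{n\le n_1}u_n$. Its residual is
$$e=\dot v-B_t(v,v)=-\sum_{i,j\le n_1,\ i+j\ge n_1}B_t(u_i,u_j).$$
In the Euclidean norm, $|B_t(X,Y)|\lesssim\sqrt T|X||Y|$. Proposition 6.1 and (4.4) give
$$\mathbb E\int_0^\delta\big(|e|+\|De\|\big)dt\le T^C(2/3)^{n_1},\qquad\mathbb E\sup_{t\le\delta}\|Dv\|\le1+\mathbb E\int_0^\delta\|D\dot v\|\,dt\le T^C.$$
Put $K=\exp(\ell^{3/2})$. Let $\mathcal E$ be the event that the first integral is at most $e^{-\ell^2/4}$ and that $\sup\|Dv\|\le K$. By Markov's inequality, $\mathbb P(\mathcal E^c)\le\exp(-\ell^{4/3})$.

Let $\mathcal S(t)$ be the propagator of $\dot X=2B_t(v,X)$. Since $v\in\mathcal H$, the symmetries of $b$ show that its generator is $-i\sigma$ times a Hermitian matrix. Hence $\mathcal S^*\sigma\mathcal S=\sigma$ and $\|\mathcal S^{-1}\|=\|\mathcal S\|$. Differentiating the equation for $v$ with respect to $u_0$ gives
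$$Dv(t)=\mathcal S(t)\Big(1+\int_0^t\mathcal S(s)^{-1}De(s)\,ds\Big).$$
On $\mathcal E$, the integral has norm at most $1/2$ as long as $\|\mathcal S\|\le3K$. By continuity, $\|\mathcal S\|\le2K$ on $[0,\delta]$.

Write the exact solution as $u=v+\mathcal SY$. Then $Y(0)=0$ and
$$\dot Y=\mathcal S^{-1}\big(B_t(\mathcal SY,\mathcal SY)-e\big).$$
A second continuity argument gives $|Y|\le4Ke^{-\ell^2/4}$. Thus, on $\mathcal E$, the solution exists on $[0,\delta]$ and $|u-v|\le e^{-\ell^2/5}$. This proves (ii).

### 7.2 The spectrum

By (4.4) and Proposition 6.1, $\|v(t,\xi)\|_{L^4}\lesssim1$. Consequently
$$\mathbb E\big(\mathbf 1_{\mathcal E}|u(t,\xi)|^2\big)=\mathbb E|v(t,\xi)|^2+O\big(\mathbb P(\mathcal E^c)^{1/2}+e^{-\ell^2/5}\big),$$
$$\mathbb E|v(t,\xi)|^2=\sum_{n\le n_0}W_n(t,\xi)+O\big(n_0(2/3)^{n_0}\big).$$
By Proposition 5.1 and (2.2), the last sum equals $f(t,\xi)+O(T^{-c}+2^{-n_0})$. The total error is $O(e^{-n_0/3})$, which proves (iii).

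For (iv), the differential of $\operatorname{Av}_k\chi(k)|v(t,k,+)|^2$ has norm at most $2N^{-1}|v|\,\|Dv\|$. This is $O(N^{-1/2})$ in $L^2$. By the Maurey–Pisier inequality, the standard deviation of this average is $O(N^{-1/2})$. Its mean has just been computed, and $u$ is close to $v$ on $\mathcal E$. This proves (iv) and completes the proof of Theorem 1.1. ∎

## A. Proof of Proposition 1.1

Take $\mathcal Z=\{0,(\pi,\dots,\pi)\}$. A phase with three equal signs has modulus at least $3\omega_0$. Any other phase has, up to an overall sign, the form
$$\Omega(k)=\omega_0+\sum_{j=1}^d\Big(\frac{|z_j|^2}2\pm\operatorname{Re}(z_je^{ik_j})\Big),\qquad z_j=1\pm e^{-ip_j}. \tag{A.1}$$
The two signs do not depend on $j$. The minimum of (A.1) over $p$ and $k$ is $\omega_0-d/2$.

If $p$ is close to $\mathcal Z$, the $|z_j|$ are all close to $0$ or all close to $2$. Then $\Omega\ge\omega_0/2$, which proves (H1) for small $c_0$.

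In general, $\Omega\ge\omega_0-\sum_j\min(|z_j|,1/2)$. Take $c_0<(\omega_0-1)/10$. If $S$ is nonempty, at least three coordinates then satisfy $|z_j|\ge(\omega_0-1)/(2d)$.

**Proof of (H2).** The summands in (A.1) are independent. For the three coordinates just found, their densities are uniformly bounded in $L^{7/4}$, hence in $L^{3/2}$. Young's inequality $L^{3/2}*L^{3/2}*L^{3/2}\subset L^\infty$ gives $|S|\lesssim\eta$.

Restricting one coordinate to a set of small measure gains a power of this measure. For one of the three coordinates, this follows by interpolating between $L^1$ and $L^{7/4}$. For any other coordinate it follows from Fubini's theorem. Since $\det\nabla^2\omega=\prod_j\cos k_j$, each condition in (H2) restricts some coordinate to a set of measure $O(r^{1/d})$.

**Proof of (H3).** We have $\Theta_y=\text{const}-\sum_j\operatorname{Re}(z_j'e^{ik_j})$, where $z_j'=1\pm e^{iy_j}$. Moreover
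$$|z'|\gtrsim|y|_{\mathcal Z},\qquad|z'-z|\gtrsim|y+p|_{\mathcal Z}.$$
The first two bounds of (H3) follow from $|\{x:|\cos x-\tau'|\le r\}|\lesssim r^{1/2}$.

For the third, let $D=\operatorname{dist}(z',\mathbb Rz)$. Majorize the two indicator functions by Fejér kernels, and use the decay of the Bessel function $J_0$. The measure to be estimated is at most
$$C\eta r\int_{|s|\le1/r}\int_{\mathbb R}\prod_j\langle tz_j+sz_j'\rangle^{-1/2}dt\,ds.$$
The product of the powers $-1/10$ is at most $\langle sD\rangle^{-1/10}$. By Hölder's inequality, the product of the remaining powers $-2/5$ in the three coordinates has bounded integral in $t$. The measure is therefore $O(\eta(r/D)^{1/10})$.

Finally, write $z'=\mu z+O(D)$ with $\mu$ real. Since $|z|\gtrsim1$, $\mu$ is bounded. Both $z$ and $z'$ satisfy $|z|^2=2\sum_j\operatorname{Re}z_j$, so $|\mu(\mu-1)|\lesssim D$. It follows that $\min(|z'|,|z'-z|)\lesssim D$. This proves (H3), with $\kappa$ small enough. ∎
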